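\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\gK}{\mathbf{K}}
\newcommand{\gP}{\mathbf{P}}
\newcommand{\gD}{\mathbf{D}}
\newcommand{\Cond}{\mathbf{C}}
\newcommand{\vo}{\mathfrak{o}}
\newcommand{\vp}{\mathfrak{p}}
\newcommand{\vl}{\mathfrak{l}}
\newcommand{\vn}{\mathfrak{n}}
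\newcommand{\id}{\mathbf{1}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\Four}{\mathfrak{F}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Nr}{Nr}

\title{On the Weyl Bound for Cube-Free Hecke Characters: A Short Proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the Weyl-type bound of Balkanova, Frolenkov and Wu for Hecke characters of cube-free conductor, including the polynomial dependence on the discriminant. Motohashi's formula is replaced by an inequality, which we derive from positivity and Poisson summation. The test functions come from the mirabolic subgroup, and no special functions are needed to estimate their transforms. The argument works over every number field.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The Weyl Bound via a Motohashi-type Inequality}

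Let $\chi$ be a unitary Hecke character of analytic conductor $\Cond(\chi)$. Convexity bounds $L(1/2,\chi)$ by $\Cond(\chi)^{1/4+\epsilon}$, and a bound with $1/6$ in place of $1/4$ is said to be of Weyl type. For the Riemann zeta function such a bound goes back to Weyl, Hardy and Littlewood. Conrey--Iwaniec \cite{CI} obtained it for quadratic Dirichlet characters. Petrow--Young obtained it for Dirichlet characters of cube-free conductor \cite{PY1}, and later for all conductors \cite{PY2}. Over number fields, Nelson \cite{Ne} treated characters of cube-free conductor which are trivial at infinity. Balkanova--Frolenkov--Wu \cite[Theorem 1.1]{BFW} allowed arbitrary archimedean components when the field is totally real. We give a simpler proof of their theorem, in the following form.

\begin{theorem} \label{Main}
There is an absolute constant $A$ with the following property. Let $F$ be a number field of degree $r$ and absolute discriminant $D_F$, and let $\chi$ be a unitary Hecke character of $F$ of cube-free conductor. For every $\epsilon>0$,
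$$ L\left(\tfrac12,\chi\right) \ll_{r,\epsilon} D_F^{A}\, \Cond(\chi)^{\frac16+\epsilon}. $$
\end{theorem}

The works \cite{CI,PY1,PY2,Ne,BFW} place $|L(1/2,\chi)|^6$ in a cubic moment of non-negative $L$-values for $\PGL_2$. They then convert this moment into a fourth moment for $\GL_1$ by some version of Motohashi's formula \cite{Mo}. Only an inequality is needed for this purpose, and the inequality is much easier to prove than the formula.

Let $S_\chi$ consist of the archimedean places and the places where $\chi$ ramifies. Choose two distinct \emph{auxiliary primes} $\vl_+,\vl_- \notin S_\chi$ and put $S=S_\chi\cup\{\vl_+,\vl_-\}$. In \S\ref{sec:Wt} we attach to an \emph{admissible pair} of test functions at $v\in S_\chi$, and to a fixed pair at $\vl_\pm$, a weight $h_v(\tau)\geq 0$ and a dual weight $\widetilde H_v(s,\omega_v)$. For a Hecke character $\omega$ unramified outside $S$ put
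\begin{equation} \label{eq:Z}
Z(s,\omega)=L(s,\omega)^2L(1-s,\overline\omega)^2\prod_{v\in S}\widetilde H_v(s,\omega_v),
\end{equation}
and put $Z(s,\omega)=0$ for all other $\omega$. The measure $\ud\omega$ and the positive constants $V,\kappa_F$ below are defined in \S\ref{sec:Prelim}.

\begin{theorem} \label{Ineq}
For any choice of admissible pairs,
$$ \frac{\kappa_F}{12}\int_{-1}^{1}\frac{|L^S(\frac12+i\tau,\chi)|^6}{|L^S(1+2i\tau,\chi^2)|^2}\prod_{v\in S}h_v(\tau)\,\ud\tau \ \leq\ \int Z\left(\tfrac12,\omega\right)\ud\omega+\frac1V\left(\Res_{s=1}-\Res_{s=0}\right)Z(s,\id). $$
\end{theorem}

\subsection{Main Local Result}

Write $C=\Cond(\chi)$ and $C_v=\Cond(\chi_v)$. One construction supplies the test functions at all places of $S_\chi$.

\begin{theorem} \label{Local}
Suppose that $\chi$ has cube-free conductor. At each $v\in S_\chi$ there is an admissible pair with the following properties.
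\begin{itemize}
\item[(1)] $h_v(\tau)\gg C_v^{-1}$ for $|\tau|\leq1$.
\item[(2)] For every unitary character $\omega$ of $F_v^\times$,
$$ \widetilde H_v\left(\tfrac12,\omega\right)\ll
\begin{cases} C_v^{-1+\epsilon}\min\left(1,C_v/\Cond(\omega)\right)^2 & \text{if } v\mid\infty,\\
C_v^{-1}\,\id_{\Cond(\omega)\leq C_v} & \text{if } v<\infty. \end{cases} $$
\end{itemize}
\end{theorem}

\subsection{Main Global Steps}

We write $X\preccurlyeq Y$ for $X\ll_{r,\epsilon}D_F^{O(1)}C^{O(\epsilon)}Y$. The auxiliary primes will be taken of small norm. The residues in Theorem \ref{Ineq} are then $\preccurlyeq1$, and this requires no cancellation (\S\ref{sec:Deg}).

The integral over $\omega$ is controlled by a fourth moment. Given $Q_v\geq1$ for $v\mid\infty$, and $Q_\vp=\Nr(\vp)^{k_\vp}$ with integers $k_\vp\geq1$ for finite $\vp\in S$, put $Q=\prod_{v\in S}Q_v$. Let $\B$ be the set of Hecke characters $\omega$ which are unramified outside $S$ and satisfy $\Cond(\omega_v)\leq Q_v$ for all $v\in S$.

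\begin{theorem} \label{Fourth}
We have $\int_{\B}|L(\frac12,\omega)|^4\,\ud\omega\ll_{r,\epsilon}D_F^{O(1)}Q^{1+\epsilon}$.
\end{theorem}

These estimates combine to give a sixth moment bound, from which Theorem \ref{Main} follows by Cauchy's formula.

\begin{proposition} \label{Sixth}
If $\chi$ has cube-free conductor, then
$$ \int_{-1}^{1}\frac{|L(\frac12+i\tau,\chi)|^6}{|L(1+2i\tau,\chi^2)|^2}\,\ud\tau\preccurlyeq C. $$
\end{proposition}

\subsection{Discussion on Methods}

\subsubsection{Comparison with the Original Proof}

Two deep inputs are shared with \cite{CI,PY1,Ne,BFW}: the non-negativity of central values for $\PGL_2$, and the Riemann hypothesis over finite fields. The other results we quote are textbook material, and all are listed in \S\ref{sec:Quoted}. No result of \cite{BFW}, \cite{Ne} or \cite{Wu} is used. The proof in \cite{BFW} is the only earlier proof of the full totally real case that we know. Three of its main components are replaced here.

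\begin{itemize}
\item[(1)] It starts from Wu's version of Motohashi's formula \cite{Wu}, which is proved by meromorphic continuation in three variables. Here two difference operators at $\vl_\pm$ make the global integrals converge absolutely. Cusp forms are discarded by positivity before any of their periods is computed.
\item[(2)] At real places it inverts Motohashi's transform by Kontorovich--Lebedev theory, and then finds uniform asymptotics for a value of ${}_3F_2$ \cite[\S3, \S6]{BFW}. Here the dual weight is the double integral \eqref{eq:Double}, whose amplitude is a fixed bump function. Ordinary stationary phase bounds it. This answers a question raised in \cite[\S1.4.1]{BFW}.
\item[(3)] It obtains the fourth moment from a second reciprocity formula \cite[\S7]{BFW}. Here a large sieve inequality, proved in one paragraph, is enough.
\end{itemize}

The explicit inversion formula of \cite{BFW} has independent interest, and our method does not recover it.

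\begin{remark}
Some preprints of late 2026, such as \cite{Liu}, address the Riemann hypothesis itself for certain families, which would give the Lindel\"of bound wherever it applies. We use nothing of that kind.
\end{remark}

\subsubsection{Sources of the Ideas}

The cubic moment strategy is due to Conrey--Iwaniec, the family to Petrow--Young, and the description by torus periods to Michel--Venkatesh \cite{MV} and Nelson \cite{Ne}. From Wu \cite{Wu}, who builds on Bruggeman--Motohashi \cite{BM}, we take the Godement--Jacquet kernel, the Poisson summation in the off-diagonal entries, and the shape of the right hand side of Theorem \ref{Ineq}. Removing unwanted terms at auxiliary places is a familiar device from simple trace formulae.

At finite places our test function is a variant of the one in \cite{Ne} and \cite[\S4]{BFW}, and it leads to the same double integral as in the latter. The computation modulo $\vp^2$ follows \cite{PY1}. The reduction of the sum modulo $\vp$ to Katz's hypergeometric sums is an idea of Xi \cite{Xi}. At archimedean places the construction is akin to a twist of the analytic newvectors of Jana--Nelson \cite{JN}; see \cite{BJN,Ya,Ye} for other uses of such vectors. The proof of the large sieve is Gallagher's \cite{Ga}; see also \cite{Du} for number fields.

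\section{Preliminaries} \label{sec:Prelim}

\subsection{Notation and Convention}

Let $\A$ be the ring of adeles of $F$ and let $\I=F^\times\backslash\A^\times$. We write $|\cdot|_v$ and $|\cdot|_\A$ for the normalized absolute values, and $|\cdot|$ for the usual modulus of a complex number. Characters are unitary. $L$-functions do not include archimedean factors, so we set $L_v=1$ for $v\mid\infty$. A superscript $S$ removes the Euler factors in $S$.

At a finite place, $\vo,\vp,\varpi,q$ are the valuation ring, its maximal ideal, a uniformizer and the size of the residue field. A character of conductor $\vp^n$ has $\Cond=q^n$. The measures $\ud x$ and $\ud^\times x$ give mass $1$ to $\vo$ and $\vo^\times$ respectively.

At an archimedean place put $d=d_v=[F_v:\R]$, so that $|x|_v=|x|^d$. We use Lebesgue measure $\ud x$ and $\ud^\times x=\ud x/|x|_v$. A character $\omega$ of $F_v^\times$ has a \emph{parameter} $\mu\in F_v$, defined by $\omega(e^z)=e^{i\Re(\mu z)}$ for $z\in F_v$. We put $\Cond(\omega)=(1+|\mu|)^d$, which agrees with the usual definitions up to a bounded factor. The global conductor is the product of the local ones.

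Let $V$ be the volume of the norm one subgroup of $\I$. The class number formula, the lower bound for regulators \cite{Fr} and convexity give $1\ll_r V\ll_r D_F$. Let $\ud\omega$ be the Plancherel measure on the dual of $\I$. On each line $\{\omega|\cdot|_\A^{it}\}$ it equals $\ud t/(2\pi V)$.

Let $G=\GL_2$ and $[G]=\A^\times G(F)\backslash G(\A)$. Let $\gD$ be the diagonal torus, $a(y)=\mathrm{diag}(y,1)$, and $\gK_v$ the standard maximal compact subgroup. Matrices are written $x=\left(\begin{smallmatrix}x_1&x_2\\x_3&x_4\end{smallmatrix}\right)$. The Haar measure on $G(F_v)$ is $|\det x|_v^{-2}\ud x$ if $v\mid\infty$, and gives $\gK_v$ mass $1$ otherwise. We use it to identify functions with measures. We put $\phi^*(g)=\overline{\phi(g^{-1})}$, and write $R$ for the right regular action on $[G]$.

The number $\epsilon>0$ is small in terms of $r$. Outside \S\ref{sec:Ineq}, implied constants depend at most on $r$ and $\epsilon$ unless indicated. In $\preccurlyeq$ the exponent of $D_F$ is absolute. The norm of the conductor of $\chi$ has at most $\log_2C$ prime divisors, so we can and do choose the auxiliary primes with $\Nr(\vl_\pm)\ll(\log 2C)^{2r}$. Then
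\begin{equation} \label{eq:Harmless}
\Nr(\vl_\pm)^{O(1)}\preccurlyeq1,\qquad c^{|S|}\preccurlyeq1\quad\text{for every constant } c=c(r,\epsilon).
\end{equation}

\subsection{Quoted Results} \label{sec:Quoted}

We use Tate's theory \cite{Ta}, the continuation and polynomial growth of standard $L$-functions for $\GL_2$ \cite[Chapter 5]{IK}, and the convexity bound for Hecke $L$-functions \cite{Ra}. We also use the following four results.

\subsubsection{Non-negativity} \label{q:Guo}
If $\pi$ is a cuspidal representation of $\PGL_2(\A)$, then $L^S(1/2,\pi)\geq0$. See \cite{Guo}, or \cite[Theorem 1]{LR} and the sentence following it.

\subsubsection{Hypergeometric Sums} \label{q:Katz}
Let $\psi$ be a non-trivial additive character of $\mathbb F_q$. Let $\chi_i,\chi_j'$ $(1\leq i,j\leq3)$ be characters of $\mathbb F_q^\times$ with $\chi_i\neq\chi'_j$ for all $i,j$. By \cite[Theorem 8.4.2]{Ka},
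$$ \Big|\sum_{y_1y_2y_3=x_1x_2x_3\neq0}\ \prod_{i=1}^3\chi_i(y_i)\overline{\chi_i'(x_i)}\psi(y_i-x_i)\Big|\leq3q^{5/2}. $$

\subsubsection{Spectral Decomposition} \label{q:Spec}
See \cite[\S\S3--5]{GJ}. For a Hecke character $\eta$, let $\pi(\eta)$ be the representation unitarily induced from $(\eta,\eta^{-1})$. It is normed by the probability measure on $\prod_v\gK_v$. Let $E(e)$ be the Eisenstein series of $e\in\pi(\eta)$. A function $u\in C_c^\infty([G])$ orthogonal to the characters of the determinant has a finite positive spectral measure $\nu_u$, carried by the cuspidal representations and the $\pi(\eta)$. If $\mathcal L(\pi)\geq0$ for all these $\pi$, and if $e_\tau\in\pi(\chi|\cdot|_\A^{i\tau})$ is a measurable family of smooth vectors of norm at most $1$, then
\begin{equation} \label{eq:Bessel}
\int\mathcal L(\pi)\,\ud\nu_u(\pi)\geq\kappa_F\int_{-1}^1\mathcal L\left(\pi(\chi|\cdot|_\A^{i\tau})\right)|\langle E(e_\tau),u\rangle|^2\,\ud\tau.
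\end{equation}
With our measures the Plancherel constant is $\kappa_F\asymp_r(D_F^{1/2}V)^{-1}$.

\subsubsection{Stationary Phase} \label{q:SP}
See \cite[Theorems 7.7.1, 7.7.5]{Ho}. Let $U\subset\R^k$ be open. Let $\varphi$ be real and run over a bounded subset of $C^\infty(U)$, and let $f$ run over a bounded subset of $C_c^\infty(U)$. Consider $\int fe^{i\lambda\varphi}$ for $\lambda\geq0$.
\begin{itemize}
\item[(a)] If $|\nabla\varphi|\gg1$, the integral is $\ll_N(1+\lambda)^{-N}$ for every $N$.
\item[(b)] If $|\nabla\varphi|+|\det\nabla^2\varphi|\gg1$, it is $\ll(1+\lambda)^{-k/2}$.
\item[(c)] If in (b) the only critical point is a fixed $x_0$, its modulus for $\lambda\geq1$ is
$$ (2\pi/\lambda)^{k/2}|\det\nabla^2\varphi(x_0)|^{-1/2}|f(x_0)|+O(\lambda^{-k/2-1}). $$
\end{itemize}
If $\varphi$ is the real part of a holomorphic function, these hypotheses can be checked on the complex gradient and Hessian.

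\subsection{Weight Functions} \label{sec:Wt}

Let $v\in S$ and $\eta=\chi_v|\cdot|_v^{i\tau}$. For a Schwartz function $\Phi\in\Sch(F_v^2)$ on row vectors, define
$$ \rho(g)\Phi(\xi)=\eta(\det g)|\det g|_v^{1/2}\Phi(\xi g),\qquad e_\Phi(g)=\int_{F_v^\times}\rho(g)\Phi(0,t)\,\eta(t)^2|t|_v\,\ud^\times t, $$
$$ \ell(\Phi)=\iint\Phi(t_1,t_2)\,\eta(t_1t_2)|t_1t_2|_v^{1/2}\,\ud^\times t_1\ud^\times t_2. $$
Thus $e_\Phi$ is the Godement section in the local induced representation, and $\ell$ is invariant under $\rho(\gD(F_v))$.

\begin{definition}
A pair $\phi_v\in C_c^\infty(G(F_v))$, $\Phi_v\in\Sch(F_v^2)$ is \emph{admissible} if $\|e_{\Phi_v}\|_{L^2(\gK_v)}\leq1$ for $|\tau|\leq1$ and if, when $v\mid\infty$, we have $x_1x_4\neq0$ on the support of $\phi_v*\phi_v^*$.
\end{definition}

At $v=\vl_\pm$ we always take
$$ \phi_v=\id_{\gK_v}-\id_{n_\pm\gK_v},\qquad\Phi_v=(1-q^{-1})\id_{\vo^2},\qquad n_+=\begin{pmatrix}1&\varpi^{-1}\\0&1\end{pmatrix},\quad n_-=\begin{pmatrix}1&0\\ \varpi^{-1}&1\end{pmatrix}. $$
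At $\vl_+$ we also need the element of the spherical Hecke algebra
$$ m_s=(1+q^{2s-2})\id_{\gK_v}-q^{s-3/2}\id_{\gK_va(\varpi)\gK_v}. $$
It acts on spherical vectors of a representation $\pi_v$ of $\PGL_2(F_v)$ by $L_v(1-s,\pi_v)^{-1}$.

Put $\Psi_v=|\det|_v^{-1}(\phi_v*\phi_v^*)$, except that at $\vl_+$ we put $\Psi_v=|\det|_v^{-1}(\phi_v*m_{1/2}*\phi_v^*)$. Extended by zero, $\Psi_v$ is a Schwartz function on $\Mat_2(F_v)$. The weight and the dual weight are
$$ h_v(\tau)=|\ell(\rho(\phi_v)\Phi_v)|^2,\qquad\widetilde H_v(s,\omega)=\frac{\widetilde h_v(s,\omega)}{L_v(s,\omega)^2L_v(1-s,\overline\omega)^2}, $$
where
$$ \widetilde h_v(s,\omega)=\int\Psi_v(x)\,\omega\Big(\frac{x_1x_4}{x_2x_3}\Big)|x_1x_4|_v^{s}\,|x_2x_3|_v^{1-s}\prod_{i=1}^4\ud^\times x_i. $$
This Tate integral converges absolutely for $0<\Re s<1$ and continues meromorphically.

\subsection{Mirabolic Test Functions}

Let $v\in S_\chi$. Let $\gP\subset G$ be the stabilizer of the column vector $(1,1)^t$. It consists of the matrices
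$$ p(x,y)=\begin{pmatrix}1+x&-x\\-y&1+y\end{pmatrix},\qquad\det p(x,y)=1+x+y\neq0, $$
and its action on row vectors preserves $\xi_1+\xi_2$. Let $\alpha$ and $\beta$ be smooth compactly supported probability measures on $\gD(F_v)$ and $\gP(F_v)$. We take
\begin{equation} \label{eq:Phi}
\phi_v=\alpha*\big((\overline\chi_v\circ\det)\,\beta\big).
\end{equation}
Multiplication $\gD\times\gP\to G$ is an open embedding, so $\phi_v\in C_c^\infty(G(F_v))$.

Define a function $w$, which does not depend on $\chi_v$, by
$$ w(x,y)\,\ud x\ud y=c_v|1+x+y|_v\,\ud(\beta*\beta^*)(p(x,y)). $$
Here $c_v=1$ if $v\mid\infty$, and $c_v=\zeta_v(1)^3/\zeta_v(2)$ with $\zeta_v(s)=(1-q^{-s})^{-1}$ otherwise.

\begin{lemma}
For the test function \eqref{eq:Phi} we have
\begin{equation} \label{eq:Avg}
h_v(\tau)=|\ell(\Phi_v^\beta)|^2,\qquad\text{where}\quad\Phi^\beta(\xi)=\int\Phi(\xi p)|\det p|_v^{1/2+i\tau}\,\ud\beta(p).
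\end{equation}
For $0<\Re s<1$ we have
\begin{equation} \label{eq:Double}
\widetilde h_v(s,\omega)=\iint\overline\chi_v(1+x+y)k(x)k(y)w(x,y)\,\ud x\ud y,\qquad k(x)=\omega\Big(\frac{1+x}{x}\Big)\frac{|1+x|_v^{s-1}}{|x|_v^{s}}.
\end{equation}
\end{lemma}

\begin{proof}
The first formula follows from the invariance of $\ell$. For the second, pass to the Haar measure of $G(F_v)$. Then $\widetilde h_v$ is $c_v$ times the integral of
$$ \omega(x_1x_4/x_2x_3)\,|x_1x_4|_v^{s-1}|x_2x_3|_v^{-s}|\det x|_v $$
against the measure $\phi_v*\phi_v^*$. Since $\overline\chi_v\circ\det$ is a unitary character, this measure is $\alpha*\big((\overline\chi_v\circ\det)(\beta*\beta^*)\big)*\alpha^*$. The integrand is invariant under $\gD(F_v)$ on both sides, so $\alpha$ and $\alpha^*$ drop out. Its value at $p(x,y)$ is $k(x)k(y)|1+x+y|_v$.
\end{proof}

\section{Local Analysis at Archimedean Places}

This section proves Theorem \ref{Local} for $v\mid\infty$. Let $T$ be the parameter of $\chi_v$, so that $C_v=(1+|T|)^d$. Let $\delta>0$ be a sufficiently small absolute constant.

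\subsection{Choice of Test Function}

Given $0<\delta_1\leq\delta$, choose a smooth function $b\geq0$ on $F_v^2$, supported in $|\xi_1-1|,|\xi_2-1|\leq\delta_1$ and equal to $1$ near $(1,1)$. Choose $\beta$ so close to the identity that $w$ is supported in $|x|,|y|\leq\delta$, and that every $p=p(x,y)$ in the support of $\beta$ satisfies $|x|,|y|\leq\delta_1$ and $b((1,1)p)=1$. Fix any $\alpha$. Then $x_1x_4\neq0$ on the support of $\phi_v*\phi_v^*$. Put
$$ \Phi(\xi)=b(\xi)\,e^{-i\Re(T(\xi_1+\xi_2))}. $$
The exponential is invariant under $\gP$, so
$$ \ell(\Phi^\beta)=\iint b^\beta(t_1,t_2)\,|t_1t_2|_v^{-1/2+i\tau}\,e^{i\Re(T(\log t_1-t_1+\log t_2-t_2))}\,\ud t_1\ud t_2. $$

First take $\delta_1=\delta$. The phase has the single critical point $(1,1)$, which is non-degenerate, and $|b^\beta(1,1)|\geq1/2$ for $|\tau|\leq1$. By \S\ref{q:SP} (c) there is an absolute $T_0\geq1$ such that $|\ell(\Phi^\beta)|\gg C_v^{-1}$ whenever $|T|\geq T_0$. If $|T|<T_0$, take $\delta_1=\delta/T_0$ instead. The argument of the integrand then varies by $O(\delta)$, and $|\ell(\Phi^\beta)|\gg1$. Only two choices of $(b,\beta)$ occur for each $d$, so constants depending on them are absolute.

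Next let $g\in\gK_v$ have bottom row $\xi$. Then $e_\Phi(g)=0$ unless $\xi_2/\xi_1=1+O(\delta)$. In that case $|\xi_1|\asymp1$, and rescaling $t$ gives
$$ |e_\Phi(g)|\asymp\Big|\int b(t,t\xi_2/\xi_1)\,|t|_v^{2i\tau}\,e^{i\Re(T(2\log t-(1+\xi_2/\xi_1)t))}\,\ud t\Big|\ll C_v^{-1/2} $$
by \S\ref{q:SP} (b). Take $\Phi_v=cC_v^{1/2}\Phi$ with a small constant $c>0$. The pair $(\phi_v,\Phi_v)$ is admissible, and $h_v(\tau)\gg C_v^{-1}$ by \eqref{eq:Avg}. This proves part (1).

\subsection{Dual Weight Estimation}

Let $\omega$ have parameter $\mu$. Fix a smooth partition of unity $1=\sum_Xg(x/X)$ on $F_v^\times$, where $X$ runs over a discrete cocompact subgroup and $g$ is compactly supported in $|x-1|<1/2$. Insert it in both variables of \eqref{eq:Double}, with $s=1/2$. Only terms with $|X|,|Y|\leq2\delta$ occur. After the substitution $(x,y)\mapsto(Xx,Yy)$, such a term becomes
$$ |XY|_v^{1/2}\iint f(x,y)\,e^{i\Re\varphi(x,y)}\,\ud x\ud y,\qquad\varphi=-T\log(1+Xx+Yy)+\mu\log\frac{(1+Xx)(1+Yy)}{xy}. $$
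Here $f$ lies in a fixed bounded subset of $C_c^\infty(U)$, where $U=\{|x-1|,|y-1|<1/2\}$.

Put $\lambda=|TX|+|TY|+|\mu|$. We may assume $\lambda>0$, since for $T=\mu=0$ the trivial bound suffices. Write $(TX,TY,\mu)=\lambda(a_1,a_2,a_3)$. By Taylor's formula,
$$ -\varphi/\lambda=a_1x+a_2y+a_3\log x+a_3\log y+O(\delta), $$
and each derivative of the error is also $O(\delta)$. If $|a_3|\geq1/10$, the Hessian determinant of $\varphi/\lambda$ is $a_3^2(xy)^{-2}+O(\delta)$, of modulus $\gg1$. If $|a_3|<1/10$, then $|a_1+a_3/x|+|a_2+a_3/y|\geq1/2$, so the gradient is $\gg1$. In either case \S\ref{q:SP} (b) bounds the integral by $(1+\lambda)^{-d}$. By symmetry we may sum over $|Y|\leq|X|$, and we obtain
$$ \widetilde h_v\left(\tfrac12,\omega\right)\ll\sum_{|X|\leq1}\frac{|X|^d}{(1+|TX|)^d}\ll\frac{\log2C_v}{C_v}. $$

If $|\mu|\geq|T|$, then $|a_1|+|a_2|\leq4\delta$, so the gradient is $\gg1$ for all $X,Y$. Now \S\ref{q:SP} (a) gives $\widetilde h_v(1/2,\omega)\ll\Cond(\omega)^{-3}$. The two bounds prove part (2).

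\begin{remark}
At a complex place the phase in \eqref{eq:Double} can have a degenerate critical point, at $x=y=(-1\pm i)/2$. Compare the discussion of complex places in the introduction of \cite{Ne}. These points lie outside the support of $w$, which is why we need no hypothesis on $F$.
\end{remark}

\section{Local Analysis at non-Archimedean Places}

We first prove Theorem \ref{Local} at a place where $\chi_v$ has conductor $\vp^n$ with $n\in\{1,2\}$. The auxiliary primes are treated in \S\ref{sec:Aux}.

\subsection{Choice of Test Function}

Let $\alpha$ and $\beta$ be the Haar probability measures on $\gD(F_v)\cap\gK_v$ and $\gP(F_v)\cap\gK_v$. Let $\psi$ be an additive character trivial on $\vp^n$ but not on $\vp^{n-1}$, and put
$$ \Phi(\xi)=\id_{\vo^2}(\xi)\,\psi(\xi_1+\xi_2). $$
Then $\Phi^\beta=\Phi$. Moreover $\ell(\Phi)$ is the square of a Gauss sum, so $|\ell(\Phi)|=\zeta_v(1)^2q^{-n}$.

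The bottom row $\xi$ of $g\in\gK_v$ is equidistributed among the primitive vectors of $\vo^2$. Hence $z=\xi_1+\xi_2$ has density at most $\zeta_v(2)$, and Plancherel's formula gives
$$ \|e_\Phi\|^2\leq\zeta_v(2)\zeta_v(1)^2\int_{F_v}\Big|\int_\vo\eta(t)^2\psi(tz)\,\ud t\Big|^2\ud z=\zeta_v(2)\zeta_v(1)^2q^{-n}\leq9q^{-n}. $$
So $\Phi_v=\frac13q^{n/2}\Phi$ gives an admissible pair with $h_v(\tau)\geq q^{-n}/9$. This proves part (1).

\subsection{Dual Weight Estimation}

The function $w$ is a constant $\leq16$ on the set where $x,y\in\vo$ and $1+x+y\in\vo^\times$, and it vanishes elsewhere. Regard $\chi_v$ as a primitive character $\chi$ modulo $\vp^n$, equal to zero on $\vp$. We must estimate
$$ W=\iint_{\vo^2}\overline\chi(1+x+y)k(x)k(y)\,\ud x\ud y,\qquad k(x)=\omega\Big(\frac{1+x}{x}\Big)|x(1+x)|_v^{-1/2}. $$
Let $\omega$ have conductor $\vp^m$. Part (2) amounts to $W=0$ for $m>n$, and $W\ll q^{-n}$ for $m\leq n$. Put $\Sigma=\vp\cup(-1+\vp)$. The reflection $x\mapsto-1-x$ exchanges the two halves of $\Sigma$ and replaces $\omega$ by $\overline\omega$ in $k$.

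\subsubsection{Case $m>n$} \label{sec:Large}
We claim that $k$ has integral zero over every coset $B\subset\vo$ of $\vp^n$, so that $W=0$. By reflection we may assume that $1+x$ is a unit on $B$. Then $u=x/(1+x)$ maps $B$ isometrically onto a coset $B'\subset\vo$ of $\vp^n$, and $k(x)=\overline\omega(u)|u|_v^{-1/2}$. The claim follows because $B'$ is stable under $1+\vp^n$, on which $\omega$ is non-trivial.

\subsubsection{Case $m<n$}
The function $k$ is constant on each coset of $\vp$ outside $\Sigma$. If $n=1$, it equals $1$ there. Since $\chi$ has mean zero, we may then replace $k$ by $k-1$ in both variables. This gives $|W|\leq\left(\int_\Sigma|k-1|\right)^2\ll q^{-1}$.

If $n=2$, then $\chi$ has mean zero on every coset of $\vp$, so only $x,y\in\Sigma$ contribute. As $1+x+y$ is a unit, $x$ and $y$ lie in the same half of $\Sigma$. By reflection it suffices to treat $x,y\in\vp$. There $\chi(1+x+y)=\chi(1+x)\chi(1+y)$, and we obtain the square of
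$$ \int_\vp\overline\chi(1+x)\,\overline\omega(x)\,|x|_v^{-1/2}\,\ud x. $$
The part over $\vp^2$ is trivially $O(q^{-1})$. The rest has the modulus of $q^{-3/2}$ times a Gauss sum over $\mathbb F_q$, so it is at most $q^{-1}$. Hence $W\ll q^{-2}$.

\subsubsection{Case $m=n$}
If $B\subset\vp$, the coset $B'$ of \S\ref{sec:Large} is stable under $\vo^\times\cap(1+\vp^{n-1})$. So the cosets inside $\Sigma$ contribute nothing, and $W=q^{-2n}W_0$ with
$$ W_0=\sum_{\substack{x,y\bmod\vp^n\\x,y\notin\Sigma}}\overline\chi(1+x+y)\,\omega\Big(\frac{(1+x)(1+y)}{xy}\Big). $$

Let $n=2$. Write $\chi(1+\varpi z)=\psi_1(z)$ and $\omega(1+\varpi z)=\psi_1(\gamma z)$, with $\psi_1$ a non-trivial additive character of $\mathbb F_q$ and $\gamma\in\mathbb F_q^\times$. The sum over the $q^2$ lifts of a class $(x,y)$ modulo $\vp$ vanishes unless
$$ x(1+x)=y(1+y)=-\gamma(1+x+y)\neq0\quad\text{in }\mathbb F_q. $$
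The first equation reads $(x-y)(1+x+y)=0$, so $x=y$. The second is then a monic quadratic equation for $x$. Hence $|W_0|\leq2q^2$.

Let $n=1$. The substitution $u_1=x/(1+x)$, $u_2=y/(1+y)$ gives
$$ W_0=\sum_{u_1,u_2\in\mathbb F_q^\times}\chi(1-u_1)\chi(1-u_2)\overline\chi(1-u_1u_2)\,\overline\omega(u_1u_2). $$
Expand the first three factors by Gauss sums, with any non-trivial $\psi_1$. Then
$$ q^{3/2}|W_0|=\Big|\sum_{y_1,y_2,t,u_1,u_2\in\mathbb F_q^\times}\overline\chi(y_1y_2)\chi(t)\overline\omega(u_1u_2)\,\psi_1\big(y_1(1-u_1)+y_2(1-u_2)+t(1-u_1u_2)\big)\Big|. $$
Put $x_1=y_1u_1$, $x_2=y_2u_2$, $x_3=-t$ and $y_3=-tu_1u_2$. Up to sign, the sum becomes that of \S\ref{q:Katz} for the triples $(\overline\chi,\overline\chi,\overline\omega)$ and $(\id,\id,\overline{\chi\omega})$. These have no common entry, because $\chi\neq\id$ and $\omega\neq\id$. Hence $|W_0|\leq3q$. The proof of Theorem \ref{Local} is complete.

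\subsection{Auxiliary Primes} \label{sec:Aux}

\begin{lemma} \label{Aux}
Let $v=\vl_\pm$. The pair $(\phi_v,\Phi_v)$ is admissible and $h_v(\tau)=1$. The dual weight $\widetilde H_v(s,\omega)$ vanishes unless $\Cond(\omega)\leq q^6$, and is $\ll q^{O(1)}$ for $-1\leq\Re s\leq2$.
\end{lemma}

\begin{proof}
We have $\|e_{\Phi_v}\|=(1-q^{-1})|L_v(1,\eta^2)|\leq1$. At $\vl_+$ the function $\rho(\phi_v)\id_{\vo^2}$ equals
$$ \id_{\vo^\times}(\xi_1)\big(\id_\vo(\xi_2)-\id_\vo(\xi_2+\xi_1\varpi^{-1})\big), $$
and at $\vl_-$ the variables are exchanged. Put $z=\eta(\varpi)q^{-1/2}$, so that $qz\overline z=1$. Then
$$ \ell(\rho(\phi_v)\Phi_v)=(1-q^{-1})\Big(\frac1{1-z}-\frac1{(q-1)z}\Big)=\frac{1-\overline z}{1-z}, $$
which has modulus $1$.

Let $\Psi'=|\det|_v^{-1}m_{1/2}$ at $\vl_+$, and $\Psi'=\id_{\gK_v}$ at $\vl_-$. Then
\begin{equation} \label{eq:Diff}
\Psi_v(x)=\Psi'(x)-\Psi'(n_\pm^{-1}x)-\Psi'(xn_\pm)+\Psi'(n_\pm^{-1}xn_\pm).
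\end{equation}
So $\Psi_v$ is $O(1)$, is supported in $\Mat_2(\vp^{-2})$, and is constant on cosets of $\Mat_2(\vp^4)$. Thus $\widetilde h_v$ is a combination of at most $q^{24}$ products of four Tate integrals, each over a coset of $\vp^4$ in $\vp^{-2}$. Such an integral vanishes unless $\omega$ is trivial on $1+\vp^6$. After division by its $L$-factor it is $\ll q^{O(1)}$.
\end{proof}

\section{A Motohashi-type Inequality} \label{sec:Ineq}

We now prove Theorem \ref{Ineq}. The estimates in this section serve only to justify convergence, so their constants may depend on all the data.

Put $\Psi_v=\id_{\Mat_2(\vo_v)}$ for $v\notin S$, and $\Psi=\otimes_v\Psi_v$. We shall evaluate, and then bound from below, the integral
$$ \Theta=\iint_{\I^2}\mathcal K(a(y_1),a(y_2))\,\ud^\times y_1\ud^\times y_2,\qquad\mathcal K(g,g')=\int_\I\sum_{\xi\in\Mat_2(F)}\Psi(zg^{-1}\xi g')\,|\det(zg^{-1}g')|_\A\,\ud^\times z. $$
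For $\Xi\in\Sch(\A^k)$ and $t\in\I^k$, write $\theta_\Xi(t)=\sum_{\xi\in F^k}\Xi(t_1\xi_1,\dots,t_k\xi_k)$. Let $\Four_j$ be the self-dual Fourier transform in the $j$-th variable. We use, in each variable, the standard estimate
\begin{equation} \label{eq:Theta}
\sum_{\xi\in F^\times}|f(t\xi)|\ll_N|t|_\A^{-1}(1+|t|_\A)^{-N},\qquad f\in\Sch(\A).
\end{equation}

\subsection{Poisson Summation}

For $\Xi\in\Sch(\A^4)$ consider Tate's integral
$$ Z_\Xi(s,\omega)=\int_{(\A^\times)^4}\Xi(t)\,\omega(t_1t_2t_3t_4)|t_1t_2t_3t_4|_\A^s\,\ud^\times t. $$
It converges for $\Re s>1$ and continues meromorphically, with poles only where $\omega|\cdot|_\A^s$ is $\id$ or $|\cdot|_\A$. It decays rapidly in $\omega|\cdot|_\A^s$ in vertical strips. It satisfies $Z_\Xi(s,\omega)=Z_{\widehat\Xi}(1-s,\overline\omega)$, where $\widehat\Xi=\Four_1\Four_2\Four_3\Four_4\Xi$.

\begin{lemma} \label{Hecke}
Suppose that for all $i\neq j$ the integral $\int_\A\Xi(x)\,\ud x_j$ vanishes when $x_i=0$. Then
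$$ \int_{t_1t_2t_3t_4=1}\theta_\Xi(t)\,\ud^\times t=\int Z_\Xi\left(\tfrac12,\omega\right)\ud\omega+\frac1V\left(\Res_{s=1}-\Res_{s=0}\right)Z_\Xi(s,\id), $$
and the left hand side converges absolutely.
\end{lemma}

\begin{proof}
For $y\in\I$, let $J(y)$ be the integral of $\theta_\Xi$ over $t_1t_2t_3t_4=y$. We first show that it converges absolutely and locally uniformly. Let $y$ stay in a compact set and let $\|t\|=\max_k|t_k|_\A^{\pm1}$ be large. If $|t_i|_\A$ is the largest and $|t_j|_\A$ the smallest of the four norms, then both $|t_i|_\A$ and $|t_j|_\A^{-1}$ are $\gg\|t\|^{1/3}$. Apply Poisson summation in every variable with $|t_k|_\A<1$. By hypothesis the transformed function vanishes on $x_i=x_j=0$. So \eqref{eq:Theta} gives $\theta_\Xi(t)\ll_N\|t\|^{-N}$.

Let $\theta^\times$ be the part of $\theta_\Xi$ with $\xi\in(F^\times)^4$. The corresponding integral $J^\times(y)$ converges by \eqref{eq:Theta}, and has Mellin transform $Z_\Xi$. Invert on $\Re s=2$ and move to $\Re s=1/2$. This gives $J^\times=M+R_1$, where
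$$ M(y)=\int Z_\Xi\left(\tfrac12,\omega\right)\overline\omega(y)|y|_\A^{-1/2}\,\ud\omega,\qquad R_c(y)=\frac1V\Res_{s=c}Z_\Xi(s,\id)|y|_\A^{-s}. $$

We claim that $P=J-J^\times$ is a polynomial in $\log|y|_\A$. Fix $z\in\I$, and let $\Delta_k$ be the difference operator for $t_k\mapsto zt_k$. Each term of $\theta_\Xi-\theta^\times$ is independent of some $t_k$, so it is killed by $\Delta_1\Delta_2\Delta_3\Delta_4$. Hence $n\mapsto P(yz^n)$ is a polynomial of degree at most $3$ on $\Z$. If $|z|_\A=1$, this polynomial is bounded and therefore constant. So $P$ is a continuous function of $\log|y|_\A$ with vanishing fourth differences, which proves the claim.

Thus $J=M+R_1+P$. Poisson summation gives $\theta_\Xi(t)=|t_1t_2t_3t_4|_\A^{-1}\theta_{\widehat\Xi}(t^{-1})$, so the same argument applies to $\widehat\Xi$. With the functional equation it yields $J=M-R_0+|y|_\A^{-1}P'$, for another polynomial $P'$ in $\log|y|_\A$. Therefore
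$$ P+R_0=|y|_\A^{-1}P'-R_1. $$
The left side is a polynomial in $\log|y|_\A$, and the right side is $|y|_\A^{-1}$ times such a polynomial. Both must vanish, and $J(1)=M(1)+R_1(1)-R_0(1)$.
\end{proof}

\begin{proposition} \label{Geom}
The integral $\Theta$ converges absolutely and equals the right hand side in Theorem \ref{Ineq}.
\end{proposition}

\begin{proof}
Let $\Xi=\Four_2\Four_3\Psi$. By Poisson summation in the two off-diagonal entries, the integrand of $\Theta$ at $(z,y_1,y_2)$ is
$$ \theta_\Xi\big(zy_2/y_1,\ y_1/z,\ 1/(zy_2),\ z\big). $$
This parametrizes the torus $t_1t_2t_3t_4=1$ and preserves measure. Tate's functional equation in the second and third variables, followed by the Euler factorization, identifies $Z_\Xi$ with \eqref{eq:Z}.

It remains to check the hypothesis of Lemma \ref{Hecke}. For $i\in\{1,4\}$ it holds by admissibility at an archimedean place. For $i=2$ it says that the three integrals
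$$ \iint\Psi\,\ud x_1\ud x_2,\qquad\iint\Psi\,\ud x_2\ud x_4,\qquad\int\Psi|_{x_3=0}\,\ud x_2 $$
vanish. The first and third are unchanged when $\Psi$ is translated on the left by $n_+$. The second is unchanged when $\Psi$ is translated on the right by $n_+$. So all three vanish by \eqref{eq:Diff}. The case $i=3$ is the same, with $n_-$.
\end{proof}

\subsection{Positivity}

Put $\phi_v=\id_{\gK_v}$ for $v\notin S$, and $\phi=\otimes_v\phi_v$. For $Y>1$ let $\I_Y=\{y\in\I:Y^{-1}\leq|y|_\A\leq Y\}$, a compact set. There is a unique $u=u_Y\in C_c^\infty([G])$ such that
\begin{equation} \label{eq:u}
\langle\varphi,u\rangle=\int_{\I_Y}R(\phi)\varphi(a(y))\,\ud^\times y
\end{equation}
for all continuous $\varphi$ on $[G]$. It is obtained by integrating the kernel of $R(\phi^*)$ over $a(\I_Y)$ in the second variable. It is right $\gK_v$-invariant for $v\notin S_\chi$. It is orthogonal to the characters of the determinant, because $\det n_\pm=1$. Put
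$$ \mathcal L(s,\pi)=L^S(s,\pi)\,L_{\vl_+}(1-s,\pi_{\vl_+})^{-1}. $$

\begin{lemma} \label{Pos}
We have $\mathcal L(1/2,\pi)\geq0$ for $\nu_u$-almost all $\pi$, and
$$ \iint_{\I_Y^2}\mathcal K(a(y_1),a(y_2))\,\ud^\times y_1\ud^\times y_2=\int\mathcal L\left(\tfrac12,\pi\right)\ud\nu_u(\pi). $$
\end{lemma}

\begin{proof}
For $\Re s>3/2$ the function
$$ \mathbf t_s=m_s\otimes\bigotimes_{v\notin S}\id_{\Mat_2(\vo_v)}|\det|_v^{s+1/2} $$
is integrable. By Hecke's identity it acts on spherical vectors of $\pi$ by $\mathcal L(s,\pi)$. Write $\phi*\mathbf t_s*\phi^*=\Psi_s|\det|_\A^{s+1/2}$. Then $\Psi_s$ is a combination of two fixed functions in $\Sch(\Mat_2(\A))$ with entire coefficients, and $\Psi_{1/2}=\Psi$. Its archimedean components vanish on singular matrices. So the kernel of $R(\phi*\mathbf t_s*\phi^*)$ is
$$ \mathcal K_s(g,g')=\int_\I\sum_{\xi\in\Mat_2(F)}\Psi_s(zg^{-1}\xi g')\,|\det(zg^{-1}g')|_\A^{s+1/2}\,\ud^\times z. $$
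For $\Re s>3/2$ we deduce that
\begin{equation} \label{eq:Cont}
\iint_{\I_Y^2}\mathcal K_s(a(y_1),a(y_2))\,\ud^\times y_1\ud^\times y_2=\langle R(\mathbf t_s)u,u\rangle=\int\mathcal L(s,\pi)\,\ud\nu_u(\pi).
\end{equation}

We have $\Psi_s(0)=0$, and $\int\Psi_s=0$ by \eqref{eq:Diff} at $\vl_-$. Hence the sum over $\xi$ decays rapidly as $|z|_\A\to\infty$ and, by Poisson summation, as $|z|_\A\to0$. The decay is locally uniform in $(s,g,g')$. So the left side of \eqref{eq:Cont} is entire.

Each $\mathcal L(s,\pi)$ is entire as well. This is clear for cuspidal $\pi$. For $\pi=\pi(\eta)$ we have, with $q=\Nr(\vl_+)$,
\begin{equation} \label{eq:LEis}
\mathcal L(s,\pi(\eta))=\prod_\pm L^S(s,\eta^{\pm1})\big(1-\eta^{\mp1}(\vl_+)q^{s-1}\big),
\end{equation}
and the second factor cancels the possible pole of the first. Locally uniformly in $\Re s>0$, the function $\mathcal L(s,\pi)$ is bounded by a power of the analytic conductor of $\pi$. The measure $\nu_u$ integrates every such power, since $u$ has finite level and all its Casimir derivatives are square integrable. So the right side of \eqref{eq:Cont} is holomorphic for $\Re s>0$, and the two sides agree at $s=1/2$.

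Finally, $L^S(1/2,\pi)\geq0$ by \S\ref{q:Guo} if $\pi$ is cuspidal, while $L^S(1/2,\pi(\eta))=|L^S(1/2,\eta)|^2$. The operator $R(\id_{\gK_va(\varpi)\gK_v})$ is self-adjoint of norm at most $q+1$. So the eigenvalues of $m_{1/2}$ are non-negative too.
\end{proof}

\subsection{Contribution of One Eisenstein Series}

Put $\Phi_v=\id_{\vo_v^2}$ for $v\notin S$, and $\Phi=\otimes_v\Phi_v$. Let $\eta=\chi|\cdot|_\A^{i\tau}$ with $|\tau|\leq1$ and $\eta^2\neq\id$; this excludes at most one $\tau$. The global section $e_\Phi\in\pi(\eta)$ and its Eisenstein series
\begin{equation} \label{eq:Eis}
E(e_\Phi)(g)=\int_\I\sum_{0\neq\xi\in F^2}\rho(g)\Phi(t\xi)\,\eta(t)^2|t|_\A\,\ud^\times t
\end{equation}
are defined by replacing $\eta$ with $\eta|\cdot|_\A^s$ and continuing from $\Re s>1/2$ to $s=0$. By admissibility, the vector $e_\tau=e_\Phi/L^S(1,\eta^2)$ has norm at most $1$.

\begin{lemma} \label{Period}
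We have $\lim_{Y\to\infty}|\langle E(e_\Phi),u_Y\rangle|^2=|L^S(1/2,\eta)|^4\prod_{v\in S}h_v(\tau)$.
\end{lemma}

\begin{proof}
Let $\Phi'=\rho(\phi)\Phi$, so that $R(\phi)E(e_\Phi)=E(e_{\Phi'})$. The factor at $\vl_+$, computed in the proof of Lemma \ref{Aux}, vanishes for $\xi_1=0$ and has integral zero in $\xi_2$. The factor at $\vl_-$ has the same properties with the variables exchanged. So $\Phi'$ and all its partial Fourier transforms vanish on both axes. By Poisson summation and \eqref{eq:Theta}, $\theta_{\Phi'}$ decays rapidly in every direction of $\I^2$.

The same holds for every twist $\eta|\cdot|_\A^s$, so \eqref{eq:Eis} converges as it stands for $\Phi'$. By \eqref{eq:u} and the substitution $(t_1,t_2)=(ty,t)$,
$$ \lim_{Y\to\infty}\langle E(e_\Phi),u_Y\rangle=\iint_{\I^2}\theta_{\Phi'}(t_1,t_2)\,\eta(t_1t_2)|t_1t_2|_\A^{1/2}\,\ud^\times t_1\ud^\times t_2=L^S\left(\tfrac12,\eta\right)^2\prod_{v\in S}\ell(\Phi'_v). $$
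The last equality follows by unfolding for large $\Re s$ and continuing to $s=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Ineq}]
Apply \eqref{eq:Bessel} to the identity in Lemma \ref{Pos}. By \eqref{eq:LEis},
$$ \mathcal L\left(\tfrac12,\pi(\eta)\right)\geq(1-2^{-1/2})^2\left|L^S\left(\tfrac12,\eta\right)\right|^2\geq\tfrac1{12}\left|L^S\left(\tfrac12,\eta\right)\right|^2. $$
Let $Y\to\infty$. The integral of $\mathcal K$ tends to $\Theta$, which is evaluated in Proposition \ref{Geom}. Fatou's lemma and Lemma \ref{Period} give the required lower bound for it.
\end{proof}

\section{Degenerate Terms} \label{sec:Deg}

From now on the test functions are those constructed in the proof of Theorem \ref{Local}.

\begin{lemma} \label{Deg}
The residues of $Z(s,\id)$ at $s=0$ and $s=1$ are $\preccurlyeq1$.
\end{lemma}

\begin{proof}
Let $s$ lie on one of the circles $|s|=\epsilon$, $|s-1|=\epsilon$. There $\zeta_F(s)\zeta_F(1-s)\ll D_F$ by convexity. In view of Cauchy's formula, Lemma \ref{Aux} and \eqref{eq:Harmless}, it suffices to show that $\widetilde H_v(s,\id)\ll C_v^{6\epsilon}$ for $v\in S_\chi$.

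Let $v\mid\infty$. The integral \eqref{eq:Double} has the form $\iint f(x,y)|xy|_v^{-s}\,\ud x\ud y$ over $|x|,|y|\leq1$. Here $f$ is entire in $s$, and for bounded $s$ it satisfies $f\ll1$ and $\nabla f\ll1+|T|$. Write
$$ f(x,y)=f(0,0)+f_1(x)+f_2(y)+f_{12}(x,y), $$
where $f_1(x)=f(x,0)-f(0,0)$ and $f_2(y)=f(0,y)-f(0,0)$. Interpolating between the two bounds for $f$ gives
$$ f_1(x)\ll(C_v|x|_v)^{2\epsilon},\qquad f_2(y)\ll(C_v|y|_v)^{2\epsilon},\qquad f_{12}(x,y)\ll(C_v^2|xy|_v)^{2\epsilon}. $$
Moreover $\int_{|x|\leq1}|x|_v^{-s}\,\ud x$ is a constant multiple of $1/(1-s)$. Integrating the four terms separately continues \eqref{eq:Double} to $\Re s<1+2\epsilon$, and bounds it by $O(C_v^{4\epsilon})$ on both circles.

Let $v<\infty$. In \eqref{eq:Double} the factor $\overline\chi_v(1+x+y)w(x,y)$ is $O(1)$ and depends only on $x,y$ modulo $\vp^n$. Hence $\widetilde H_v(s,\id)\ll\left(\sum_B|I_B(s)|\right)^2$, where $B$ runs over the cosets of $\vp^n$ in $\vo$ and
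$$ I_B(s)=(1-q^{-s})(1-q^{s-1})\int_B|1+x|_v^{s-1}|x|_v^{-s}\,\ud x. $$
For $B=\vp^n$ this is the entire function $(1-q^{-s})(1-q^{-1})q^{n(s-1)}$, which is $\ll q^{3\epsilon}$. For $B=-1+\vp^n$, replace $s$ by $1-s$. On the remaining cosets $|x(1+x)|_v\geq q^{-1}$, and together they contribute $O(q^{2\epsilon})$.
\end{proof}

\section{Fourth Moment Bound}

\subsection{A Large Sieve Inequality}

We use the notation of Theorem \ref{Fourth}. An integral ideal $\vn$ prime to $S$ is identified with an idele which generates it and has component $1$ at the places of $S$.

\begin{lemma} \label{Sieve}
For $N\geq1$ and complex numbers $c_\vn$, indexed by such ideals of norm at most $N$,
$$ \int_\B\Big|\sum_\vn c_\vn\,\omega(\vn)\Big|^2\ud\omega\ll(Q+N)\sum_\vn|c_\vn|^2. $$
In particular $\B$ has measure $\ll Q$.
\end{lemma}

\begin{proof}
Define $U=\prod_vU_v\subset\A^\times$ as follows. Outside $S$ take $U_v=\vo_v^\times$. For finite $\vp\in S$ take $U_\vp=1+\vp^{k_\vp}$. For $v\mid\infty$ let $U_v$ be given by $|x-1|\leq Q_v^{-1/d_v}/(4r)$. Then $\Vol(U)\gg1/Q$, and $|\int_U\omega|\geq\Vol(U)/2$ for $\omega\in\B$. The function
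$$ f(y)=\sum_\vn c_\vn\sum_{\xi\in F^\times}\id_{\vn U}(\xi y) $$
on $\I$ has Fourier transform $\sum_\vn c_\vn\omega(\vn)\int_U\omega$. Let $M$ be the largest number of pairs $(\vn,\xi)$ with $\xi y\in\vn U$, for a single idele $y$. By Plancherel's formula and Cauchy--Schwarz, the left hand side of the lemma is
$$ \ll\Vol(U)^{-2}\|f\|^2\leq M\Vol(U)^{-1}\sum_\vn|c_\vn|^2. $$

It remains to show that $M\ll1+N/Q$. If there is a pair for $y$, then $|y|_\A\gg1/N$. In each pair $\xi$ determines $\vn$. For two distinct values $\xi,\xi'$, the quantity $|(\xi-\xi')y|_v$ is at most $1$ outside $S$ and at most $1/Q_v$ in $S$. Fix $v_0\mid\infty$. The product formula gives $|(\xi-\xi')y|_{v_0}\gg Q/(NQ_{v_0})$. The set $U_{v_0}$ can contain only $O(1+N/Q)$ points with this spacing.
\end{proof}

\subsection{Reduction to Dirichlet Polynomials}

\begin{proof}[Proof of Theorem \ref{Fourth}]
Put $X=D_FQ$ and $\sigma=\Re s$. For $\omega\in\B$ the functional equation reads $L(1/2-s,\omega)=\gamma(s)L(1/2+s,\overline\omega)$. Here $\gamma$ is holomorphic for $\sigma\geq0$, where Stirling's formula gives $\gamma(s)\ll_\sigma(X(1+|s|)^r)^\sigma$.

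Integrate $L(1/2+s,\omega)^2X^se^{s^2}/s$ around the strip $|\sigma|\leq2$, and apply the functional equation on the left edge. We get
$$ L\left(\tfrac12,\omega\right)^2=\sum_\pm\int_{(2)}W_\pm(s,\omega)\sum_{\vn}\frac{d(\vn)\,\omega^{\pm1}(\vn)}{\Nr(\vn)^{1/2+s}}\,\ud s-\mathcal R(\omega). $$
Here $d(\vn)$ is the divisor function and $\vn$ runs over the ideals prime to $S$. The Euler factors in $S$ are included in $W_\pm$. These functions are holomorphic for $\sigma>0$ and satisfy $W_\pm\ll_\sigma X^{\sigma+\epsilon}e^{-|s|}$, uniformly in $\omega$.

The residue $\mathcal R(\omega)$ occurs only for $\omega=|\cdot|_\A^{it}$, and comes from $s=1/2-it$. It is $\ll D_F^{O(1)}X^{1/2+\epsilon}e^{-|t|}$, so the integral of its square is $\ll D_F^{O(1)}X^{1+2\epsilon}$.

For the terms with $\Nr(\vn)>X^{1+\epsilon}$, move the contour to $\sigma=2+3/\epsilon$. They contribute $O(1)$. For the other terms, move it to $\sigma=\epsilon$ and use the bound for $W_\pm$. Then square, and apply Cauchy--Schwarz in $s$ and Lemma \ref{Sieve}. Since $\sum_\vn d(\vn)^2\Nr(\vn)^{-1-2\epsilon}\leq\zeta(1+2\epsilon)^{4r}$, the result is $\ll X^{1+5\epsilon}$. Renaming $\epsilon$ finishes the proof.
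\end{proof}

\section{Proof of Central Result}

\subsection{The Sixth Moment}

\begin{proof}[Proof of Proposition \ref{Sixth}]
Let $Z(1/2,\omega)\neq0$. For $v\mid\infty$, let $j_v\geq0$ be the least integer with $\Cond(\omega_v)\leq2^{j_v}C_v$, and put $j=\sum_vj_v$. By Theorem \ref{Local} (2) and Lemma \ref{Aux}, $\omega$ belongs to the set $\B$ defined by
$$ Q_v=2^{j_v}C_v\quad(v\mid\infty),\qquad Q_\vp=C_\vp\quad(\vp\in S_\chi\text{ finite}),\qquad Q_{\vl_\pm}=\Nr(\vl_\pm)^6. $$
By the same results and \eqref{eq:Harmless}, we have $Z(1/2,\omega)\preccurlyeq4^{-j}C^{-1}|L(1/2,\omega)|^4$. Theorem \ref{Fourth} therefore gives
$$ \int\left|Z\left(\tfrac12,\omega\right)\right|\ud\omega\preccurlyeq\sum_{(j_v)}4^{-j}\,2^{(1+\epsilon)j}\ll1. $$
Together with Lemma \ref{Deg}, this shows that the right hand side in Theorem \ref{Ineq} is $\preccurlyeq1$.

On the left hand side, $\kappa_F^{-1}\preccurlyeq1$. Also $\prod_{v\in S}h_v(\tau)^{-1}\preccurlyeq C$, by Theorem \ref{Local} (1) and Lemma \ref{Aux}. Each omitted Euler factor has modulus $\asymp1$, so \eqref{eq:Harmless} allows us to replace $L^S$ by $L$.
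\end{proof}

\subsection{From the Moment to the Central Value}

\begin{proof}[Proof of Theorem \ref{Main}]
If $L(1+2s,\chi^2)$ has a pole, necessarily at some $s_0\in i\R$, put $\varrho(s)=(s-s_0)/(s-s_0+1)$. Otherwise put $\varrho=1$. Then $|\varrho|\leq1$ for $\Re s\geq0$, and $|\varrho(\epsilon)|\gg1$. By convexity,
$$ \varrho(i\tau)L(1+2i\tau,\chi^2)\ll\big(D_FC(1+|\tau|)^r\big)^\epsilon. $$
For $k\in\Z$, the twist $\chi|\cdot|_\A^{ik}$ has cube-free conductor, and its analytic conductor is $\ll C(1+|k|)^r$. Proposition \ref{Sixth} for this twist gives
$$ \int_{k-1}^{k+1}\left|\varrho(i\tau)L\left(\tfrac12+i\tau,\chi\right)\right|^6\ud\tau\preccurlyeq C(1+|k|)^{2r}. $$
By H\"older's inequality, the function $f(s)=\varrho(s)L(1/2+s,\chi)e^{s^2}$ satisfies $\int_\R|f(i\tau)|\,\ud\tau\preccurlyeq C^{1/6}$.

Integrate $f(s)/(s-\epsilon)$ around the strip $0\leq\Re s\leq1$. The right edge contributes $O(1)$, and the possible pole of $L$ contributes $O(D_F)$. Hence
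$$ L\left(\tfrac12+\epsilon,\chi\right)\preccurlyeq C^{1/6}. $$
Apply this to all the characters $\chi^{\pm1}|\cdot|_\A^{it}$, and use the functional equation. We find that $L(1/2+s,\chi)e^{s^2}\preccurlyeq C^{1/6}$ on both lines $\Re s=\pm\epsilon$. The maximum principle gives the same bound at $s=0$, and renaming $\epsilon$ proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFW} O. Balkanova, D. Frolenkov and H. Wu, \emph{On Weyl's subconvex bound for cube-free Hecke characters: totally real case}, arXiv:2108.12283.

\bibitem{BJN} V. Blomer, S. Jana and P. D. Nelson, \emph{The Weyl bound for triple product $L$-functions}, Duke Math. J. \textbf{172} (2023).

\bibitem{BM} R. W. Bruggeman and Y. Motohashi, \emph{A new approach to the spectral theory of the fourth moment of the Riemann zeta-function}, J. Reine Angew. Math. \textbf{579} (2005), 75--114.

\bibitem{CI} J. B. Conrey and H. Iwaniec, \emph{The cubic moment of central values of automorphic $L$-functions}, Ann. of Math. (2) \textbf{151} (2000), 1175--1216.

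\bibitem{Du} W. Duke, \emph{Some problems in multidimensional analytic number theory}, Acta Arith. \textbf{52} (1989), 203--228.

\bibitem{Fr} E. Friedman, \emph{Analytic formulas for the regulator of a number field}, Invent. Math. \textbf{98} (1989), 599--622.

\bibitem{Ga} P. X. Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. \textbf{11} (1970), 329--339.

\bibitem{GJ} S. Gelbart and H. Jacquet, \emph{Forms of $\GL(2)$ from the analytic point of view}, Proc. Sympos. Pure Math. \textbf{33}, Part 1 (1979), 213--251.

\bibitem{Guo} J. Guo, \emph{On the positivity of the central critical values of automorphic $L$-functions for $\GL(2)$}, Duke Math. J. \textbf{83} (1996), 157--190.

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

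\bibitem{JN} S. Jana and P. D. Nelson, \emph{Analytic newvectors for $\GL_n(\R)$}, arXiv:1911.01880.

\bibitem{Ka} N. M. Katz, \emph{Exponential Sums and Differential Equations}, Ann. of Math. Stud. \textbf{124}, Princeton University Press, 1990.

\bibitem{LR} E. Lapid and S. Rallis, \emph{On the nonnegativity of $L(\frac12,\pi)$ for $\mathrm{SO}_{2n+1}$}, Ann. of Math. (2) \textbf{157} (2003), 891--917.

\bibitem{Liu} B. Liu, \emph{On the extended Riemann hypothesis for totally real and CM fields}, arXiv:2612.00545.

\bibitem{MV} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $\GL_2$}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{111} (2010), 171--271.

\bibitem{Mo} Y. Motohashi, \emph{An explicit formula for the fourth power mean of the Riemann zeta-function}, Acta Math. \textbf{170} (1993), 181--220.

\bibitem{Ne} P. D. Nelson, \emph{Eisenstein series and the cubic moment for $\PGL_2$}, arXiv:1911.06310.

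\bibitem{PY1} I. Petrow and M. P. Young, \emph{The Weyl bound for Dirichlet $L$-functions of cube-free conductor}, Ann. of Math. (2) \textbf{192} (2020), 437--486.

\bibitem{PY2} I. Petrow and M. P. Young, \emph{The fourth moment of Dirichlet $L$-functions along a coset and the Weyl bound}, Duke Math. J. \textbf{172} (2023); arXiv:1908.10346.

\bibitem{Ra} H. Rademacher, \emph{On the Phragm\'en--Lindel\"of theorem and some applications}, Math. Z. \textbf{72} (1959), 192--204.

\bibitem{Ta} J. Tate, \emph{Fourier analysis in number fields and Hecke's zeta-functions}, in: Algebraic Number Theory (J. W. S. Cassels and A. Fr\"ohlich, eds.), Academic Press, 1967, 305--347.

\bibitem{Wu} H. Wu, \emph{On Motohashi's formula}, Trans. Amer. Math. Soc. \textbf{375} (2022); arXiv:2001.09733.

\bibitem{Xi} P. Xi, \emph{A double character sum of Conrey--Iwaniec and Petrow--Young}, arXiv:2302.14681.

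\bibitem{Ya} L. Yang, \emph{Spectral reciprocity: a Fourier-analytic approach}, arXiv:2512.03305.

\bibitem{Ye} L. Ye, \emph{Stationary phase analysis for analytic newvectors and application to subconvexity problems}, arXiv:2511.22644.

\end{thebibliography}

\end{document}
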